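\documentclass{amsproc}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Qab}{\mathbb{Q}^{ab}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\GL}{\mathrm{GL}_2}
\newcommand{\Hc}{\mathrm{H}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Fr}{\mathrm{F}}
\newcommand{\Ve}{\mathrm{V}}

\begin{document}

\title{Cyclotomic torsion points on modular Jacobians}
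\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, at every level and away from the prime $2$, the torsion points of modular Jacobians over the maximal abelian extension of $\Q$. All such points of odd order on $J_1(N)$ are cuspidal, and those on $J_0(N)$ become cuspidal on $J_1(N)$. The same argument proves the odd part of the generalized Ogg conjecture on rational torsion, for $J_0(N)$ and $J_1(N)$ and for all $N$. The proof uses product expansions of modular functions, the unbounded denominators theorem and the cohomology of the Siegel distribution.
\end{abstract}

\maketitle

\section{Introduction}

Let $\eta$ be Dedekind's eta function. On the elliptic curve $X_0(11)$ one has
\begin{equation*}
\mathrm{div}\Big(\frac{\eta(11\tau)^{12}}{\eta(\tau)^{12}}\Big)=5\big((\infty)-(0)\big),
\end{equation*}
and the class of $(\infty)-(0)$ generates $J_0(11)(\Q)\cong\Z/5$. Over the maximal abelian extension $\Qab$ of $\Q$ the torsion subgroup grows to $\Z/5\times\mu_5$. The second factor is the kernel of $J_0(11)\to J_1(11)$, called the Shimura subgroup. In this example the cusps and the coverings between modular curves account for all cyclotomic torsion.

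For $N\geq1$ and $i\in\{0,1\}$ let $C_i(N)\subseteq J_i(N)(\Qab)$ be the group generated by the differences of cusps. It is finite by the theorem of Manin and Drinfeld. Let $C_i^{rat}(N)$ be the subgroup of classes of cuspidal divisors defined over $\Q$. The generalized Ogg conjecture predicts
\begin{equation}\label{eq:ogg}
J_i(N)(\Q)_{tors}=C_i^{rat}(N);
\end{equation}
see \cite{Yoo} for $i=0$ and \cite{CES,DE} for $i=1$. The larger group $J_i(N)(\Qab)_{tors}$ is finite too, by a theorem of Ribet \cite{Ri1}, and one may ask for a description of it in terms of cusps.

Mazur \cite{Ma} proved \eqref{eq:ogg} for $J_0(N)$ with $N$ prime. Ohta \cite{Oh1,Oh2} proved its odd part for $J_1(N)$ with $N$ prime, and for $J_0(N)$ with $N$ squarefree, apart from the $3$-part when $3\mid N$. For general $N$ the strongest result known to us is due to Yoo \cite{Yoo}. It gives the $p$-part for $J_0(N)$ if $p$ is odd and $p^2\nmid N$, under a further condition if $p=3$. Over $\Qab$, subgroups of multiplicative type were compared with the Shimura subgroup by Vatsal \cite{Va}. For prime $N$, Ribet has announced that $J_0(N)(\Qab)_{tors}$ is the kernel of the Eisenstein ideal. This is reported by Ozeki and Yoshida \cite{OY}, who compute the group for twelve prime levels and raise the case of composite levels.

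Here we treat all levels $N$ and all odd primes $p$. We show that
\begin{equation}\label{eq:main}
J_1(N)(\Qab)[p^\infty]=C_1(N)[p^\infty],
\end{equation}
we express $J_0(N)(\Qab)[p^\infty]/C_0(N)[p^\infty]$ through the modular units on $X_1(N)$, and we prove the $p$-part of \eqref{eq:ogg} for $i=0,1$ (Theorem \ref{th:main}). We prove nothing about the $2$-part of \eqref{eq:ogg}. Equation \eqref{eq:main} is false for $p=2$ (Remark \ref{rem:two}).

A point of order $p$ gives a function $f$ whose divisor is divisible by $p$. Mazur and Ohta study the $q$-expansion of $d\log f$ modulo $p$. We keep the whole multiplicative expansion of $f$, as a big Witt vector. By the theorem of Calegari, Dimitrov and Tang \cite{CDT} this loses no information at infinite level. The Eichler--Shimura relation then lets us match $f$ with a Siegel unit, one additive graded piece at a time. The remaining error is removed by a computation in group cohomology.

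\begin{flushleft}
{\sc Notation and conventions}
\end{flushleft}
Throughout, $p$ is an odd prime. We write $e(z)=e^{2\pi iz}$, $q=e(\tau)$ for $\tau$ in the upper half plane $\HH$, and $\zeta_M=e(1/M)$. For $d\in\hat\Z^\times$ let $\sigma_d$ be the automorphism $\zeta_M\mapsto\zeta_M^d$ of $\Qab$. Cohomology of topological groups is continuous cohomology with discrete coefficients. The curves $X_i(N)\supset Y_i(N)$ carry the $\Q$-structure given by rational $q$-expansions. For $X_1(N)$ this model is isomorphic to the other usual one via the Fricke involution.

Let $\cM$ be the multiplicative group of non-zero meromorphic modular forms of integral weight on congruence subgroups whose $q$-expansions have coefficients in $\Qab$. We use the following standard facts \cite{Sh,KM}. Every element of $\cM$ is a quotient of forms holomorphic on $\HH$, and such forms have bounded denominators. The slash action of $\SL(\Q)$ extends to an action of $\SL(\Af)$ on $\cM$ with open stabilizers. The action of $\SL(\hat\Z)$ extends to $\GL(\hat\Z)$, with $\mathrm{diag}(1,d)$ acting as $\sigma_d$ on the coefficients.

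Let $\cN_\ell\subset\SL(\Q_\ell)$ be the upper unipotent subgroup. On a form of level $M$, and on all its translates, the elements of $\cN_\ell$ act as the translations $\tau\mapsto\tau+b$ with $b\in M\Z[1/\ell]$.

Let $\cU\subset\cM$ consist of the forms without zeros or poles on $\HH$, and $\cZ\subset\cM$ of those whose order at each point of $\HH$ is divisible by $p$. We set
\begin{equation*}
U:=\cU/(\Qab)^\times,\qquad H:=\cZ/(\Qab)^\times\cM^p,
\end{equation*}
and write these groups additively. We define $Q$ by the exact sequence
\begin{equation}\label{eq:Q}
0\longrightarrow U/p\longrightarrow H\longrightarrow Q\longrightarrow0.
\end{equation}
Let $H_0\subset H$ be the image of the forms of weight $0$. It is the kernel of the weight map $H\to\Z/p$. The class of $\eta^2$ spans a complement and is fixed by $\GL(\hat\Z)$. Sections \ref{sec:units}--\ref{sec:inf} are devoted to proving $Q=0$.

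\section{Cohomology of modular units}\label{sec:units}

Let $\cS$ be the group of locally constant compactly supported functions $\Af^2\to\Z$, with the action $(\Phi\gamma)(v)=\Phi(v\gamma^{-1})$ of $\GL(\Af)$. Its module of coinvariants $D$ under the scalars $\Q_{>0}$ is the universal ordinary distribution on $(\Q/\Z)^2$. For $\Phi\in\cS$ choose $c\in\Q_{>0}$ with $\Phi(x,y+c)=\Phi(x,y)$ and put
\begin{equation}\label{eq:prod}
\Pi_\Phi:=\prod_{x\in\Q_{>0}}\ \prod_{y\in\Q/c\Z}\Big(1-e\Big(\frac{x\tau+y}{c}\Big)\Big)^{\Phi(x,y)+\Phi(-x,-y)}.
\end{equation}
This does not depend on $c$, and it depends only on the image of $\Phi$ in $D$. If $\Phi$ is the characteristic function of $a+\hat\Z^2$, with $a=(a_1,a_2)\in\Q^2$ and $0\leq a_1<1$, then
\begin{equation*}
g_a:=q^{(a_1^2-a_1+1/6)/2}\,\Pi_\Phi
\end{equation*}
is a constant multiple of a Siegel function for $a\notin\Z^2$, and equals $\eta^2$ for $a\in\Z^2$. Hence for every $\Phi$ there is a unique $b\in\Q$ with $g_\Phi:=q^b\,\Pi_\Phi\in\cU$. The weight of $g_\Phi$ is $\Phi(0)$.

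The resulting map $g:D\to U$ commutes with $\SL(\Z)$ by the transformation law of the Siegel functions. By \eqref{eq:prod} it commutes with the upper triangular matrices of $\SL(\Q)$ and with the $\sigma_d$. So it is equivariant for $\SL(\Af)$ and $\GL(\hat\Z)$.

\begin{proposition}[Kubert, Lang]\label{pr:KL}
The map $g$ identifies the even part of $D\otimes\Z[1/2]$ with $U\otimes\Z[1/2]$.
\end{proposition}

\begin{proof}
By \cite{Ku}, $D$ is torsion-free, and its subgroup of level $M\geq3$ is rationally the permutation module on the elements of order $M$ of $(\Q/\Z)^2$. The rank of its even part is therefore the number of cusps of $X(M)$. This is also the rank of the group generated by the $g_a$ with $Ma\in\Z^2$ \cite[Ch.\ 2, \S3]{KL}, whence injectivity. The Siegel functions generate the modular units up to constants and $2$-power cotorsion \cite[Ch.\ 4, \S1]{KL}, whence surjectivity.
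\end{proof}

We shall use a filtration of the kind familiar from \cite{Ku}. For a prime $r$ let $\cS_r$ be the analogue of $\cS$ on $\Q_r^2$. Let $\Omega_r:=\Z_r^2\setminus r\Z_r^2$, and let $B_r:=C(\Omega_r,\Z)/\Z$ be the locally constant functions on $\Omega_r$ modulo constants. For a finite set $T$ of primes put $\cS_T:=\bigotimes_{r\in T}\cS_r$ and $B_T:=\bigotimes_{r\in T}B_r$. Let $D_T$ be the coinvariants of $\cS_T$ under the subgroup $\langle T\rangle\subset\Q_{>0}$.

\begin{lemma}\label{le:fil}
The module $\cS_T$ is free over $\Z[\langle T\rangle]$, and $D_T$ has a finite $\GL(\hat\Z)$-stable filtration with graded pieces $B_I$, $I\subseteq T$. For $T\subseteq T'$ the map $D_T\to D_{T'}$ is injective with torsion-free cokernel, and $D=\bigcup_TD_T$.
\end{lemma}

\begin{proof}
The characteristic functions of the lattices $r^j\Z_r^2$, $j\in\Z$, are linearly independent. The quotient of $\cS_r$ by their span is $\bigoplus_jC(r^j\Omega_r,\Z)/\Z$. Tensoring these two-step filtrations gives a filtration of $\cS_T$ with one graded piece for each $I\subseteq T$. This piece is a direct sum of copies of the free abelian group $B_I$, which $\langle T\rangle$ permutes simply transitively. Hence all pieces are free over $\Z[\langle T\rangle]$, and taking coinvariants is exact on the filtration. In $D_{T'}$ the pieces with $I\subseteq T$ make up $D_T$. Finally $\cS=\varinjlim\cS_T$.
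\end{proof}

For a prime $\ell\neq p$ and $j\geq1$ we have
\begin{equation}\label{eq:van}
\Hc^i(\SL(\Z/\ell^j),\Fp)=0\quad\text{for }i=1,2.
\end{equation}
Indeed, we may take $j=1$. A Sylow $p$-subgroup is then cyclic and is inverted by an element of its normalizer, and inversion acts by $-1$ in degrees $1$ and $2$. For a finite set $S$ of primes we write $K^S:=\prod_{\ell\notin S}\SL(\Z_\ell)$.

\begin{proposition}\label{pr:coh}
The module $U/p$ has the following properties.
\begin{enumerate}
\item $\Hc^1(K^S,U/p)=0$ if $p\in S$.
\item $\Hc^1(\SL(\Q_p),U/p)=0$.
\item Let $K=\prod_rK_r$ be a closed subgroup of $\GL(\hat\Z)$. Assume that each $K_r$ is topologically generated by elements with a fixed point in $\Omega_r$. Then $U^K\to(U/p)^K$ is surjective.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition \ref{pr:KL}, $U\otimes\Z_{(p)}$ is a direct summand of $D\otimes\Z_{(p)}$, so we may replace $U$ by $D$.

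(1) Let $\ell\neq p$. The group $\SL(\Z_\ell)$ is transitive on $\Omega_\ell$ with stabilizer $\Z_\ell$, so $C(\Omega_\ell,\Fp)$ has no higher cohomology. By \eqref{eq:van}, $\Hc^1(\SL(\Z_\ell),-)$ thus vanishes on both $\Fp$ and $B_\ell/p$. The K\"unneth formula gives $\Hc^1(K^S,B_I/p)=0$ for all $I$. Now apply Lemma \ref{le:fil}.

(2) Put $G:=\SL(\Q_p)$ and let $W$ be an $\Fp$-vector space with trivial action. We claim that
\begin{equation}\label{eq:SW}
\Hc^i(G,\cS_p\otimes W)=0\quad\text{for }i=1,2.
\end{equation}
Let $\cS_p^0$ be the kernel of evaluation at the origin. Then $\cS_p^0\otimes W$ is smoothly induced from the module $C_c(\Q_p^\times,W)$ of the Borel subgroup $\Q_p^\times\ltimes\cN_p$.

The group $\cN_p=\bigcup_jp^{-j}\Z_p$ acts trivially on this module and has no higher cohomology in it, because the restriction maps on $\Hc^1(p^{-j}\Z_p,-)$ are zero. Shapiro's lemma and the Hochschild--Serre sequence \cite{CW} give
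\begin{equation*}
\Hc^i(G,\cS_p^0\otimes W)=\Hc^i(\Q_p^\times,C_c(\Q_p^\times,W))=\Hc^i(p^\Z,\Z[p^\Z]\otimes W).
\end{equation*}
This is $W$ for $i=1$ and zero otherwise.

The connecting map $W\to\Hc^1(G,\cS_p^0\otimes W)=W$ is natural in $W$, hence a scalar. It is injective since $(\cS_p\otimes W)^G=0$, so it is bijective. Consequently $\Hc^i(G,\cS_p\otimes W)$ embeds in $\Hc^i(G,W)$ for $i=1,2$. Now $\Hc^1(G,W)=0$ as $G$ is perfect. By Moore's theorem \cite{Mo}, $\Hc^2(G,W)=\mathrm{Hom}(\mu(\Q_p),W)$, which vanishes as $p$ is odd. This proves \eqref{eq:SW}.

Since $G$ is compactly generated, a cocycle in $D/p$ takes values in $D_T/p$ for some $T\ni p$. Let $T':=T\setminus\{p\}$ and let $L$ be the module of $\langle T'\rangle$-coinvariants of $\cS_T/p$. Lemma \ref{le:fil} for $T'$ shows that $L\cong\cS_p\otimes W$ as a $G$-module, for some $W$. The same lemma for $T$ shows that $L$ is free over $\Fp[p^\Z]$. Hence there is an exact sequence $0\to L\to L\to D_T/p\to0$, and \eqref{eq:SW} gives the assertion.

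(3) For a torsion-free module $L$, the map $L^K\to(L/p)^K$ is onto if and only if $\Hc^1(K,L)\otimes\Z_{(p)}=0$. This condition is stable under extensions and unions, so it suffices to treat $L=B_I$. As $(B_I/p)^K=\bigotimes_{r\in I}(B_r/p)^{K_r}$, it suffices to treat $B_r$.

Let $\varphi:\Omega_r\to\Fp$ be invariant modulo constants, so that $\varphi(vk)=\varphi(v)+\psi(k)$. Then $\psi$ is a continuous homomorphism vanishing on all elements with a fixed point, whence $\psi=0$. Thus $\varphi$ is invariant, and it lifts to an invariant $\Z$-valued function.
\end{proof}

\section{Product expansions}

Put $\mathcal{O}_M:=\Z[\zeta_M]\otimes\Z_p$, a product of complete discrete valuation rings. Let
\begin{equation*}
\Lambda_M:=1+t\,\mathcal{O}_M[[t]]\quad\text{with }t=q^{1/M},\qquad\Lambda:=\bigcup_M\Lambda_M.
\end{equation*}
Let $f\in\cM$ have level $M$ and coefficients in $\Q(\zeta_M)$. Over each factor of $\mathcal{O}_M$, Weierstrass preparation gives
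\begin{equation}\label{eq:weier}
f=c\cdot t^a\cdot\omega\cdot w,
\end{equation}
where $c$ is a constant, $\omega$ is a quotient of distinguished polynomials prime to $t$, and $w$ is an integral power series with constant term $1$. The series $w$ together form an element $\lambda(f)\in\Lambda_M$.

By uniqueness of \eqref{eq:weier}, $\lambda:\cM\to\Lambda$ is a homomorphism. It commutes with the $\sigma_d$ and with all substitutions $\tau\mapsto a\tau+b$, where $a\in\Q_{>0}$ and $b\in\Q$. Moreover $\lambda(g_\Phi)=\Pi_\Phi$.

The unbounded denominators theorem \cite{CDT} states the following. Let a function be holomorphic on $\HH$, meromorphic at the cusps and modular of integral weight for a subgroup of finite index in $\SL(\Z)$. If its expansion lies in $\Z[[q^{1/n}]]$ for some $n$, then it is modular for a congruence subgroup. We apply this to roots of modular functions, whose denominators were studied earlier in \cite{KuL}.

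\begin{proposition}\label{pr:inj}
The map $H_0\to\Lambda/\Lambda^p$ induced by $\lambda$ is injective.
\end{proposition}

\begin{proof}
Let $f\in\cZ$ have weight $0$ and satisfy $\lambda(f)\in\Lambda^p$. Without changing its class we may assume that $f$ is holomorphic on $\HH$ with leading coefficient $1$. Choose $M\geq3$ such that $f$ lies in the coordinate ring $R$ of $Y(M)$ over $E:=\Q(\zeta_M)$ and $\lambda(f)\in\Lambda_M^p$. Then $fR$ is the $p$-th power of an ideal of the Dedekind domain $R$.

Let $h$ be the holomorphic $p$-th root of $f$ on $\HH$ with leading coefficient $1$. It has coefficients in $E$, is meromorphic at the cusps, and is invariant under the kernel of a character $\Gamma(M)\to\mu_p$.

Let $\mathfrak{r}$ be a prime of $E$ above $r$, with completed local ring $\mathcal{O}_\mathfrak{r}$. The $q$-expansion maps $R$ to the principal ideal domain $\mathcal{O}_\mathfrak{r}[[t]][1/rt]$. So in the factorization \eqref{eq:weier} over $\mathcal{O}_\mathfrak{r}$ the polynomial $\omega$ is a $p$-th power. The series $w$ is a $p$-th power as well: by assumption if $r=p$, and by the binomial series if $r\neq p$. Hence the coefficients of $h$ are $\mathfrak{r}$-adically bounded. For almost all $\mathfrak{r}$ we have $f=t^aw$, and they are integral.

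Thus $h$ has bounded denominators. Its Galois conjugates are $p$-th roots of the conjugates of $f$, so they too are modular for subgroups of finite index. Apply the unbounded denominators theorem to the traces $\mathrm{Tr}_{E/\Q}(bh\eta^{24j})$, with $j$ large and $b$ running through a suitable basis of $E$. It follows that $h\in\cM$, so $f$ is trivial in $H$.
\end{proof}

\begin{lemma}\label{le:trans}
Let $x\in\Lambda_M$. If $x(\zeta t)/x(t)\in\Lambda^p$ for all roots of unity $\zeta$ of $p$-power order, then $x\in\Lambda_M^p$.
\end{lemma}

\begin{proof}
Suppose $x\notin\Lambda_M^p$. A lowest non-constant term $pbt^n$ can be removed by dividing by $(1+bt^n)^p$, and this process must stop. So we may assume $x=1+at^n+\dots$ with $a\notin p\mathcal{O}_M$. Then $x(\zeta t)/x(t)=1+a(\zeta^n-1)t^n+\dots$. If this is a $p$-th power, then $p$ divides $a(\zeta^n-1)$. This fails when the order of $\zeta$ is large, since the valuation of $\zeta^n-1$ tends to $0$.
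\end{proof}

\begin{corollary}\label{cor:p}
The group $\SL(\Q_p)$ has no non-zero invariants in $Q$.
\end{corollary}

\begin{proof}
Put $G:=\SL(\Q_p)$. Proposition \ref{pr:inj} and Lemma \ref{le:trans} give $H_0^G=0$. By Proposition \ref{pr:coh}(2), an element of $Q^G$ lifts to some $x\in H^G$. If $\gamma\in\SL(\Af)$ has trivial component at $p$, then $x\gamma-x\in H_0^G=0$. So $x$ is fixed by $\SL(\Z)$. Subtracting a multiple of the class of $\eta^2$, we obtain an $\SL(\Z)$-invariant class in $H_0$. Let $f$ be a representative of weight $0$.

For a suitable multiple $M$ of $12$, the root $f^{1/p}$ transforms by a character $\chi:\Gamma(M)\to\mu_p$ which is invariant under conjugation by $\SL(\Z)$. Then $\SL(\Z)/\ker\chi$ is a central extension of $\SL(\Z/M)$ by the image of $\chi$. This image lies in the commutator subgroup, because $\Gamma(12)$ lies in the commutator subgroup of $\SL(\Z)$. It is therefore a quotient of the Schur multiplier of $\SL(\Z/M)$, which has order at most $2$ \cite{Be}. Hence $\chi=1$, so $f$ is trivial in $H$ and $x\in U/p$.
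\end{proof}

\section{Eichler--Shimura relation}

Let $M\geq3$. By Kummer theory, $\mathcal{H}_M:=\Hc^1(Y(M)_{\Qbar},\mu_p)$ is the group of functions whose divisor on $Y(M)_{\Qbar}$ is divisible by $p$, modulo $p$-th powers.

Let $\Q(\zeta_M)\subseteq E\subseteq\Qbar$, and suppose that the class of $f$ is fixed by $\mathrm{Gal}(\Qbar/E)$. Normalizing all leading coefficients to be $1$, we have $\sigma f/f=h_\sigma^p$ for a unique cocycle $(h_\sigma)$. By Hilbert's Theorem 90 the class has a representative over $E$. The same normalization shows that a function over $E$ with trivial class is a constant times a $p$-th power over $E$. In particular, $H_0$ is the direct limit of the $\mathrm{Gal}(\Qbar/\Qab)$-invariants of the $\mathcal{H}_M$.

Over $\Z[\zeta_M,1/M]$ the curve $Y(M)$ is the complement of a finite \'etale divisor in a smooth proper curve \cite{KM}. So for $\ell\nmid Mp$ the module $\mathcal{H}_M$ is unramified at $\ell$, and specialization identifies it with $\Hc^1(Y(M)_{\overline{\mathbb{F}}_\ell},\mu_p)$.

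In this section $S$ is a finite set of primes containing $p$, and $Q_S:=Q^{K^S}$.

\begin{lemma}\label{le:level}
Every class in $Q_S$ is represented by some $f\in\cZ$ of weight $0$, of level $M$ and with coefficients in $\Q(\zeta_M)$, where $S$ is the set of prime divisors of $M$.
\end{lemma}

\begin{proof}
By Proposition \ref{pr:coh}(1) the class lifts to $H^{K^S}$, and after correction by $\eta^2$ to $H_0^{K^S}$. It thus comes from an element of $\mathcal{H}_{MM'}$ fixed by $\SL(\Z/M')$ and by $\mathrm{Gal}(\Qbar/\Qab)$, where $M$ has support $S$ and $M'$ is prime to $S$.

By \eqref{eq:van} and the Hochschild--Serre sequence, $\mathcal{H}_M$ maps isomorphically onto the $\SL(\Z/M')$-invariants of $\mathcal{H}_{MM'}$. The resulting element of $\mathcal{H}_M$ is defined over $\Qab$ and unramified outside $S$. It is therefore defined over $\Q(\zeta_{M^j})$ for some $j$. Replace $M$ by $M^j$.
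\end{proof}

Fix such an $f$ and put $t=q^{1/M}$. For $d\in(\Z/M)^\times$ choose $\gamma_d\in\SL(\Z)$ congruent to $\mathrm{diag}(d^{-1},d)$ modulo $M$, and put $f_d:=\sigma_d^{-1}(f|\gamma_d)$. Diagonal matrices commute and $-1$ acts trivially, so
\begin{equation}\label{eq:fd}
f_d|\gamma_{d'}=\sigma_{d'}f_{dd'},\qquad f_{-d}=\sigma_{-1}f_d.
\end{equation}
For a series $x(t)$ we set
\begin{equation*}
\Fr_nx:=\prod_{\zeta^n=1}x(\zeta t^{1/n}),\qquad\Ve_nx:=x(t^n).
\end{equation*}
From now on $\Lambda_M$ is written additively, and $[a]:=1-at$. This is the group of big Witt vectors of $\mathcal{O}_M$, see Appendix \ref{app}.

\begin{lemma}\label{le:ES}
For every prime $\ell\notin S$ the elements $x_d:=\lambda(f_d)$ satisfy
\begin{equation}\label{eq:ES}
\Fr_\ell x_d+\Ve_\ell\sigma_\ell x_{d\ell}\equiv\sigma_\ell x_d+\ell x_{d\ell}\pmod{p\Lambda_M}.
\end{equation}
\end{lemma}

\begin{proof}
Consider the integral matrices of determinant $\ell$ congruent to $\mathrm{diag}(1,\ell)$ modulo $M$. Their $\Gamma(M)$-cosets are represented by $\left(\begin{smallmatrix}1&jM\\0&\ell\end{smallmatrix}\right)$, $0\leq j<\ell$, and $\gamma_\ell\left(\begin{smallmatrix}\ell&0\\0&1\end{smallmatrix}\right)$. By \eqref{eq:fd} the product of the corresponding transforms of $f_d$ is $\Fr_\ell f_d\cdot\Ve_\ell\sigma_\ell f_{d\ell}$. Therefore
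\begin{equation*}
\phi:=\frac{\Fr_\ell f_d}{\sigma_\ell f_d}\cdot\frac{\Ve_\ell\sigma_\ell f_{d\ell}}{f_{d\ell}^{\,\ell}}
\end{equation*}
is a function on $Y(M)$ over $\Q(\zeta_M)$, and its divisor is divisible by $p$.

Fix a prime $\mathfrak{l}\mid\ell$ of $\Q(\zeta_M)$. By the $q$-expansion principle, the valuation of the fibre of $Y(M)$ at $\mathfrak{l}$ is the Gauss valuation of $q$-expansions. For a series $x$ of Gauss valuation $0$ we have $\Fr_\ell x\equiv\sigma_\ell x$ and $\Ve_\ell\sigma_\ell x\equiv x^\ell$ modulo $\mathfrak{l}$. So a constant multiple of $\phi$ reduces to $1$.

This multiple defines an \'etale $\mu_p$-torsor on the smooth model at $\mathfrak{l}$, trivial on the special fibre. Hence $\phi$ has trivial class in $\mathcal{H}_M$, and it is a constant times a $p$-th power over $\Q(\zeta_M)$. Applying $\lambda$ gives \eqref{eq:ES}.
\end{proof}

\begin{proposition}\label{pr:dep}
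For any choice of $\nu_r\in\cN_r$, $r\in S$, the operator $\prod_{r\in S}(\nu_r-1)$ annihilates $Q_S$.
\end{proposition}

\begin{proof}
Let $f$ and $x_d$ be as above. Choose $k\geq1$ such that each $\nu_r$ acts on $f$ and its translates as a translation $\theta_r:t\mapsto\xi_rt$ with $\xi_r^{r^k}=1$. Let $A$ be the set of positive integers divisible by none of the $r^k$, $r\in S$. Let $A_0\subset A$ be the finite subset of integers with all prime factors in $S$.

We first construct a Siegel unit which agrees with $f$ on $A_0$. By Lemma \ref{le: witt}(1) there are integers $c(d,n,\zeta)$ with
\begin{equation*}
x_d=\sum_{n\in A_0}\sum_{\zeta\in\mu_M}c(d,n,\zeta)\Ve_n[\zeta]\quad\text{in }W_{A_0}/p.
\end{equation*}
As $d\neq-d$, by \eqref{eq:fd} we can arrange that $c(-d,n,\zeta)=c(d,n,\zeta^{-1})$. Define
\begin{equation*}
y_d:=\sum_{\substack{m\geq1\\(m,M)=1}}\ \sum_{n\in A_0}\sum_{\zeta\in\mu_M}c(dm,n,\zeta)\Ve_{nm}[\zeta]\ \in\Lambda_M.
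\end{equation*}
Then $y_d=x_d$ in $W_{A_0}/p$.

Let $\ell\notin S$. Then $\Fr_\ell\Ve_{nm}[\zeta]$ equals $\Ve_{nm}[\zeta^\ell]$ if $\ell\nmid m$, and $\ell\,\Ve_{nm/\ell}[\zeta]$ if $\ell\mid m$. In $\Fr_\ell y_d$ the terms of the second kind add up to $\ell y_{d\ell}$. Those of the first kind, together with $\Ve_\ell\sigma_\ell y_{d\ell}$, add up to $\sigma_\ell y_d$. So the $y_d$ satisfy \eqref{eq:ES} too.

We claim that $z_d:=x_d-y_d$ vanishes in $W_A/p$. By Lemma \ref{le: witt}(2) we must show that $\pi_m(z_d)=0$ for all $d$ and all $m\in A$ prime to $p$. This is known for $m\in A_0$. Otherwise $m=m'\ell$ with a prime $\ell\notin S$, and \eqref{eq:ES} gives
\begin{equation*}
\pi_m(z_d)=\sigma_\ell\pi_{m'}(z_d)+\ell\,\pi_{m'}(z_{d\ell})-\sigma_\ell\pi_{m'}(\Ve_\ell z_{d\ell}).
\end{equation*}
The claim follows by induction on $m$, using Lemma \ref{le: witt}(3) for the last term.

Next define $\varepsilon:\Z\times\mu_M\to\Z$ by $\varepsilon(nm,\zeta):=c(m,n,\zeta)$ for $n\in A_0$ and $m\in\Z$ prime to $M$, and by $\varepsilon:=0$ elsewhere. This function is periodic in its first variable, with period $M\prod_{r\in S}r^k$. It satisfies $\varepsilon(-i,\zeta^{-1})=\varepsilon(i,\zeta)$ and $\varepsilon(0,\zeta)=0$. Let $\Phi\in\cS$ be supported on $M^{-1}\hat\Z^2$, with
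\begin{equation*}
\Phi(i/M,j/M):=\tfrac{p+1}{2}\,\varepsilon(i,\zeta_M^j).
\end{equation*}
Then $g_\Phi$ has weight $0$, and $\lambda(g_\Phi)=(p+1)y_1$ by \eqref{eq:prod}. By the claim and Lemma \ref{le: witt}(1),
\begin{equation*}
\lambda(f/g_\Phi)\in p\Lambda_M+\sum_{r\in S}\Ve_{r^k}\Lambda_M.
\end{equation*}
The $\theta_r$ commute, and $\theta_r$ fixes $\Ve_{r^k}\Lambda_M$ pointwise. By Proposition \ref{pr:inj}, the operator $\prod_r(\theta_r-1)$ therefore kills the class of $f/g_\Phi$ in $H_0$. Hence it kills the class of $f$ in $Q$.
\end{proof}

\section{Infinite level}\label{sec:inf}

\begin{theorem}\label{th:inf}
We have $Q=0$. In other words, every element of $\cM$ whose divisor on $\HH$ is divisible by $p$ has the form $u\,h^p$ with $u\in\cU$ and $h\in\cM$.
\end{theorem}

\begin{proof}
Suppose that $Q\neq0$. Since $Q=\bigcup_SQ_S$, there is a minimal finite set $S\ni p$ with $Q_S\neq0$. Take $0\neq x\in Q_S$. Choose $S'\subseteq S$ maximal such that
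\begin{equation*}
x':=x\prod_{r\in S'}(\nu_r-1)\neq0\quad\text{for some }\nu_r\in\cN_r.
\end{equation*}
By Proposition \ref{pr:dep} there is a prime $\ell\in S\setminus S'$, and by maximality $\cN_\ell$ fixes $x'\in Q_S$.

An open subgroup of $\SL(\Q_\ell)$ containing $\cN_\ell$ is the whole group. So $\SL(\Q_\ell)$ fixes $x'$. For $\ell=p$ this contradicts Corollary \ref{cor:p}. For $\ell\neq p$ it gives $x'\in Q_{S\setminus\{\ell\}}$, contradicting the minimality of $S$.
\end{proof}

\section{Descent to level $N$}

The Jacobians vanish for $N\leq4$, so let $N\geq5$. Let $(\Gamma,E)$ be one of the pairs
\begin{equation*}
(\Gamma_1(N),\Qab),\qquad(\Gamma_1(N),\Q),\qquad(\Gamma_0(N),\Q),
\end{equation*}
and let $Y$ be the corresponding open modular curve over $E$. Since the cusp $\infty$ is rational, we have
\begin{equation}\label{eq:pic}
\begin{aligned}
\Pic(Y_i(N)_{\Qab})&=J_i(N)(\Qab)/C_i(N),\\
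\Pic(Y_i(N)_\Q)&=J_i(N)(\Q)/C_i^{rat}(N).
\end{aligned}
\end{equation}
Let $\bar\Gamma=\prod_r\bar\Gamma_r$ be the closure of $\Gamma$ in $\SL(\hat\Z)$. We say that $h\in\cM$ \emph{has character} $\chi$ if $h|\gamma=\chi(\gamma)h$ for all $\gamma\in\bar\Gamma$.

\begin{lemma}\label{le:char}
Let $\mathfrak{a}$ be a divisor on $Y$ with $p\mathfrak{a}$ principal. Then there is an $h\in\cM$ of weight $0$, with coefficients in $E$ and with a character of $p$-power order, whose divisor on $\HH$ is the pull-back of $m\mathfrak{a}$ for some $m$ prime to $p$.
\end{lemma}

\begin{proof}
Let $K:=\bar\Gamma$ if $E=\Qab$. If $E=\Q$, let $K$ be generated by $\bar\Gamma$ and all $\mathrm{diag}(1,d)$. In each case $K=\prod K_r$, and $K_r$ is generated by its elements of the shapes $\left(\begin{smallmatrix}*&*\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\ *&*\end{smallmatrix}\right)$. These fix $(0,1)$ and $(1,0)$ respectively, so Proposition \ref{pr:coh}(3) applies.

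Let $p\mathfrak{a}=\mathrm{div}(f)$, and write $f=uh^p$ by Theorem \ref{th:inf}. The class of $u$ in $U/p$ is the class of $f$ in $H$, so it is fixed by $K$. We may therefore choose $u$ to be fixed by $K$ in $U$. Multiplying $u$ by a power of $\eta^{2p}$, we may assume that $u$ and $h$ have weight $0$.

Normalize all three leading coefficients to be $1$. Then $u$, and hence $h$, has coefficients in $E$. As $h^p=f/u$ has a character, so does $h$. Finally replace $h$ by a suitable power $h^m$.
\end{proof}

It remains to find a unit with the same character as $h$. Put $\alpha:=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\beta:=\left(\begin{smallmatrix}1&0\\-N&1\end{smallmatrix}\right)$. We call $(s,s')\in(\Q_p/\Z_p)^2$ the \emph{type} of a character $\chi$ if the $p$-parts of $\chi(\alpha)$ and $\chi(\beta)$ are $e(s)$ and $e(s')$. The type of a form with a character is given by the leading exponents of the $q$-expansions of the form and of its Fricke transform.

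For $0<a<N$ and $\delta\mid N$ we thus obtain the following units, where $\rho_a:=a^2/(2N)+N/12$.
\begin{equation*}
\begin{array}{l|c|c|c|c}
\text{unit}&\text{group}&\text{weight}&\text{coefficients}&\text{type}\\\hline
u_a:=g_{(a/N,0)}(N\tau)&\Gamma_1(N)&0&\Q&(\rho_a,\ 1/12)\\
u_a^*:=g_{(0,a/N)}(\tau)&\Gamma_1(N)&0&\Qab&(1/12,\ \rho_a)\\
v_\delta:=\eta(\delta\tau)^8&\Gamma_0(N)&4&\Q&(\delta/3,\ N/(3\delta))
\end{array}
\end{equation*}
If a form with rational coefficients has character $\chi$, then the action of $\GL(\hat\Z)$ yields
\begin{equation}\label{eq:gal}
\chi(\gamma)^d=\chi\big(\mathrm{diag}(1,d)^{-1}\,\gamma\,\mathrm{diag}(1,d)\big)\quad\text{for all }d\in\hat\Z^\times.
\end{equation}

\begin{lemma}\label{le:unit}
For $h$ as in Lemma \ref{le:char}, there is a $v\in\cU$ of weight $0$, with coefficients in $E$ and with the same character as $h$.
\end{lemma}

\begin{proof}
Let $\chi$ be the character of $h$ and $(s,s')$ its type. Let $p^k$ be the exact power of $p$ dividing $N$. The prime-to-$p$ part of the character of a unit can be removed by passing to a power, so we may ignore it.

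\emph{The case $\Gamma=\Gamma_1(N)$.} Here $\alpha$ and $\beta$ topologically generate $\bar\Gamma$. So $\chi$ is determined by its type and factors through $\bar\Gamma_p$. If $k=0$, then $\bar\Gamma_p=\SL(\Z_p)$. This group is perfect for $p\geq5$. For $p=3$ its abelianization is $\Z/3$, and a power of $u_1$ will do.

Let $k\geq1$. Conjugation by $\mathrm{diag}(1+p^k,(1+p^k)^{-1})$ shows that $p^ks=p^ks'=0$. If $E=\Q$, then \eqref{eq:gal} for $\beta$ gives $(d^2-1)s'=0$ for all $d\in\Z_p^\times$, so that moreover $3s'=0$. Note that $\rho_1$ has order $p^k$. The possible types are therefore generated by those of the following units.
\begin{itemize}
\item If $p\geq5$, take $u_1$, together with $u_1^*$ when $E=\Qab$.
\item If $p=3$ and $k=1$, take $u_1$ and $u_3$. The latter has type $(0,1/12)$.
\item If $p=3$ and $k\geq2$, take $u_1$ and $u_1^*$ when $E=\Qab$. When $E=\Q$, take $u_1$ and $v_{N/3}/v_N$. The latter has type $(0,2/3)$.
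\end{itemize}

\emph{The case $\Gamma=\Gamma_0(N)$.} Now $\bar\Gamma$ is topologically generated by $\alpha$, $\beta$ and the diagonal matrices. By \eqref{eq:gal} with $d=-1$, $\chi$ is trivial on the diagonal matrices. So again $\chi$ is determined by its type and factors through $\bar\Gamma_p$. Conjugation by diagonal matrices gives $3s=3s'=0$, so we may assume $p=3$.

If $3\mid N$, the types of $v_1$ and $v_N$ generate $(\frac13\Z/\Z)^2$. If $3\nmid N$, the character of $v_1$ generates the character group of $\SL(\Z_3)$. In both cases some product $v$ of powers of the $v_\delta$ has character $\chi$. Let $4j$ be its weight. Since $v_1^3$ has trivial character, it suffices to arrange that $3\mid j$.

If $9\mid N$, then $v_3$ has trivial character and weight $4$. If a prime $\ell\equiv2\pmod3$ divides $N$, then $v_1v_\ell$ has trivial character and weight $8$. In these two cases $j$ can be changed at will.

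Otherwise $\Gamma_0(N)$ contains an element $\gamma$ of order $3$, with fixed point $\tau_0\in\HH$. The divisor of $h$ is pulled back from $Y$, so its order at $\tau_0$ is divisible by $3$. Hence $\chi(\gamma)=1$. As $v(\tau_0)\neq0$, the equation $v|\gamma=v$ forces $3\mid j$.
\end{proof}

Let $\pi:X_1(N)\to X_0(N)$ be the natural covering, with group $\Delta=(\Z/N)^\times/\{\pm1\}$. Let $\cU_1(N)$ be the group of invertible regular functions on $Y_1(N)_{\Qab}$. By Hilbert's Theorem 90, a cocycle $\Delta\to\cU_1(N)$ is the coboundary of a rational function. The orders of this function above the $\nu_3$ elliptic points of order $3$ of $Y_0(N)$ define a map
\begin{equation*}
\partial:\Hc^1(\Delta,\cU_1(N))\longrightarrow(\Z/3)^{\nu_3}.
\end{equation*}

\begin{theorem}[Main Theorem]\label{th:main}
Let $N\geq5$ and let $p$ be an odd prime.
\begin{enumerate}
\item $J_1(N)(\Qab)[p^\infty]=C_1(N)[p^\infty]$.
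\item The map $\pi^*$ sends $J_0(N)(\Qab)[p^\infty]$ into $C_1(N)$, and there is a canonical isomorphism
\begin{equation*}
J_0(N)(\Qab)[p^\infty]\big/C_0(N)[p^\infty]\;\cong\;(\ker\partial)[p^\infty].
\end{equation*}
For $p\geq5$ the right hand side is $\Hc^1(\Delta,\cU_1(N))[p^\infty]$.
\item $J_i(N)(\Q)[p^\infty]=C_i^{rat}(N)[p^\infty]$ for $i=0,1$.
\end{enumerate}
\end{theorem}

\begin{proof}
In the notation of Lemmata \ref{le:char} and \ref{le:unit}, $h/v$ is a function on $Y$ with divisor $m\mathfrak{a}$. Hence $\Pic(Y)[p]=0$ for each of the three pairs $(\Gamma,E)$. By \eqref{eq:pic} this gives (1) and (3).

As $C_0(N)$ is finite, the quotient in (2) is the $p$-primary torsion of $\Pic(Y_0(N)_{\Qab})$. By (1) it is the $p$-primary part of the kernel of the map to $\Pic(Y_1(N)_{\Qab})$. This kernel consists of the classes of those divisors whose pull-back is principal. Taking the coboundary of a generator identifies it with the classes in $\Hc^1(\Delta,\cU_1(N))$ coming from functions whose orders are divisible by the ramification indices of $Y_1(N)\to Y_0(N)$. These indices are $1$, $2$ or $3$, so the odd part of this group is that of $\ker\partial$.
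\end{proof}

\begin{remark}
At composite level the cuspidal and Shimura subgroups need not generate the odd part of $J_0(N)(\Qab)_{tors}$. By \cite{Ri2}, the difference of the two degeneracy maps $J_0(11)\to J_0(22)$ has the Shimura subgroup as its kernel. Its image is thus isomorphic to $J_1(11)$, which has a cuspidal point of order $25$. The cuspidal and Shimura subgroups of $J_0(22)$ are both killed by $5$.
\end{remark}

\begin{remark}\label{rem:two}
Assertion (1) fails for $p=2$. The curve $X_1(14)$ is the elliptic curve $y^2+xy+y=x^3-x$, whose $2$-division field is $\Q(\sqrt{-7})$. Its cusps are all defined over the real field $\Q(\zeta_7+\zeta_7^{-1})$, so $J_1(14)[2]$ is not contained in $C_1(14)$.
\end{remark}

\appendix
\section{Witt vectors}\label{app}

We collect the facts on Witt vectors used in Proposition \ref{pr:dep}, keeping the notation $S$, $k$, $A$, $A_0$ of its proof. A reference is \cite[\S1]{He}.

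Every element of $\Lambda_M$ is uniquely a sum $\sum_{n\geq1}\Ve_n[a_n]$ with $a_n\in\mathcal{O}_M$. For a set $A'$ of positive integers closed under taking divisors, $W_{A'}$ denotes the quotient of $\Lambda_M$ by the subgroup on which $a_n=0$ for all $n\in A'$. The operators $\Fr_n$ and $\Ve_n$ commute with the $\sigma_d$ and satisfy
\begin{equation}\label{eq:FV}
\Fr_m\Fr_n=\Fr_{mn},\qquad\Fr_n\Ve_n=n,\qquad\Fr_m\Ve_n=\Ve_n\Fr_m\ \text{ for }(m,n)=1.
\end{equation}
Put $P:=\{1,p,\dots,p^{k-1}\}$. For $m$ prime to $p$ let $\pi_m(x)$ be the image of $\Fr_mx$ in $W_P/p$.

\begin{lemma}\label{le: witt}
The following assertions hold.
\begin{enumerate}
\item The group $W_{A_0}/p$ is generated by the $\Ve_n[\zeta]$ with $n\in A_0$ and $\zeta\in\mu_M$. The kernel of $\Lambda_M\to W_A$ is $\sum_{r\in S}\Ve_{r^k}\Lambda_M$.
\item Let $A'$ be $A$ or $A_0$. An element $x$ vanishes in $W_{A'}/p$ if and only if $\pi_m(x)=0$ for all $m\in A'$ prime to $p$.
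\item Let $\ell\neq p$ be a prime. Then $\pi_m(\Fr_\ell x)=\pi_{m\ell}(x)$. Moreover $\pi_m(\Ve_\ell x)$ equals $\ell\,\pi_{m/\ell}(x)$ if $\ell\mid m$, and $0$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $a\mapsto\Ve_n[a]$ identifies the additive group $\mathcal{O}_M$ with the $n$-th graded piece of the $t$-adic filtration of $\Lambda_M$, and $\mu_M$ spans $\mathcal{O}_M/p$. This gives the first statement. The second follows by grouping the terms $\Ve_n[a_n]$, $n\notin A$, according to a prime $r\in S$ with $r^k\mid n$.

(2) Since $\mathcal{O}_M$ is a $\Z_{(p)}$-algebra, the $\Fr_m$ induce an isomorphism $W_{A'}\cong\prod_mW_P$, where $m$ runs through the elements of $A'$ prime to $p$ \cite[Prop.\ 1.10]{He}.

(3) This follows from \eqref{eq:FV}, because $\Ve_\ell\Lambda_M$ maps to zero in $W_P$.
\end{proof}

\end{document}
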